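\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Rpriv}{\mathcal R^{\parallel}}
\newcommand{\Rpub}{\mathcal R^{\parallel,pub}}
\newcommand{\Qpriv}{\mathcal Q^{\parallel}}

\title{Public Coins versus Quantum Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that quantum messages cannot replace shared randomness in the
Simultaneous Message Passing (SMP) model, even when the answer is a single bit.
There is a partial Boolean function on $n$-bit inputs that needs $O(\log n)$
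classical bits if the players share random coins, and $\Omega(\sqrt n\log n)$
qubits if they do not. An exponential gap was previously known for relations,
with the lower bound $\Omega(n^{1/3})$.

The gap is the largest possible. For every $c$ between $5\log n$ and $\sqrt n$
we obtain public-coin cost $O(c)$ against quantum cost $\Omega(c\sqrt n)$, and a
known classical simulation matches this up to a constant factor. For an explicit
function we get $O(\log n)$ against $\Omega(\sqrt{n\log n})$.

The proof uses colorings whose colors are quantum states. Its last step is a
union bound over colorings, as for the partition expanders of Gavinsky and Pudl\'ak.
\end{abstract}

\section{Introduction}

In the SMP model Alice and Bob send one message each to a referee, who sees
neither input and must announce the answer. Shared randomness matters a great
deal here. The equality function costs $O(1)$ bits with public coins and
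$\Theta(\sqrt n)$ bits without them \cite{A96,NS96,BK97}. Quantum messages remove
most of this difference, as $O(\log n)$ qubits solve equality with no shared
resource \cite{BCWW01}. Yao \cite{Y03} proved that every public-coin protocol of
cost $c$ for a Boolean function can be turned into a quantum protocol of cost
$2^{O(c)}\log n$ that has no public coins. This raised the question of whether
the exponential loss can be avoided.

Gavinsky, Kempe, Regev and de Wolf \cite{GKRW06} showed that it cannot be avoided
for \emph{relations}: they gave one with public-coin cost $O(\log n)$ and quantum
cost $\Omega(n^{1/3})$. The exponential separations for many players in
\cite{MRV26} are also for relations. For functions, the particular technique of
quantum fingerprinting is well understood \cite{GKW06}, and an exponential
separation is known in the opposite direction \cite{G19}. To the best of our
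knowledge it has remained open whether some Boolean function, partial or total,
is easy with public coins and hard for all quantum protocols without them. We
answer this question with a partial function, and determine how large the gap
can be.

Our last step, which shortens the inputs, draws on the work of Gavinsky and Pudl\'ak \cite{GP14}. They view
the messages of an SMP protocol as a coloring of the vertices of a graph. The
graph is a \emph{partition expander} if, under every coloring with $K$ colors,
the colors of a random edge are distributed almost like the colors of two
independent vertices. A spectral gap guarantees this only when the degree is
polynomial in $K$. Their key observation is that a random graph achieves it with
degree logarithmic in $K$, because a union bound over colorings costs only
$\log K$ per vertex.

We need the following version of a coloring.

\begin{definition}[Quantum colorings]
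A \emph{quantum coloring} of a finite set $A$ assigns to every $a\in A$ a density
matrix $\rho_a$, all of the same dimension. Its \emph{information} is the Holevo
quantity
\[
\chi(\rho)=S\Big(\E_a\rho_a\Big)-\E_a S(\rho_a),
\]
where $a$ is uniform and $S$ is the von Neumann entropy.
\end{definition}

Two obstacles have to be overcome. First, as noted in \cite{GP14}, a fixed input
distribution cannot separate public from private coins, since the coins can be
fixed. So the hard distribution must be built for the protocol at hand. Second,
up to constant precision a message of $k$ qubits has doubly exponentially many
colors, so any argument that counts colors must depend on their number only
through its logarithm.

\subsection{Our results}

In Section~\ref{s:mix} we bound how well two quantum colorings can detect the
edges of a dense expander. The bound does not involve the number of colors. Up to
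a small additive term, it is the \emph{product} of the amounts of information
that the two colorings carry (Theorem~\ref{t:mix}).

In Section~\ref{s:explicit} we use this to separate the two models by an explicit
function, a gapped majority of inner products. Its public-coin cost is
$O(\log n)$ and its quantum cost is $\Omega(\sqrt{n\log n})$
(Corollary~\ref{c:explicit}). In particular, the exponential loss in Yao's
simulation is necessary for functions.

In Section~\ref{s:random} we shorten the inputs by passing to a random subgraph,
using a union bound over colorings in the manner of \cite{GP14}. For every
$5\log n\le c\le\sqrt n$ this gives a function with public-coin cost $O(c)$ and
quantum cost $\Omega(c\sqrt n)$ (Theorem~\ref{t:main}). Classical private-coin
protocols can always achieve cost $O(c\sqrt n)$. So, in this range and in the
worst case, qubits are no better than bits at making up for the missing coins.

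\section{Notation and known facts}\label{s:not}

We write $\log$ for the binary logarithm and measure entropies in nats. Unless
another distribution is named, expectations are over independent uniform
variables. The operator, Frobenius and trace norms are $\|\cdot\|$,
$\|\cdot\|_F$ and $\|\cdot\|_1$. We use $\|XY\|_1\le\|X\|_F\|Y\|_F$ and
$\|XY\|_F\le\|X\|\,\|Y\|_F$.

\begin{definition}[Models]
Let $f:X\times Y\to\{0,1,*\}$. A \emph{$k$-qubit protocol} consists of quantum
colorings $(\rho_x)_{x\in X}$ and $(\sigma_y)_{y\in Y}$ of dimension $2^k$,
together with an operator $0\preceq M\preceq I$. It accepts $(x,y)$ with
probability $\Tr M(\rho_x\otimes\sigma_y)$. If $f(x,y)\ne *$, its \emph{error} on
$(x,y)$ is $|\Tr M(\rho_x\otimes\sigma_y)-f(x,y)|$. We denote by $\Qpriv(f)$ the
least $k\ge1$ for which the error can be made at most $1/3$ on all such pairs.

The classical SMP complexities with error $1/3$ are denoted by $\Rpriv(f)$ for
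private coins and by $\Rpub(f)$ for public coins. They are also taken to be at
least $1$.
\end{definition}

Mixed states account for private coins, so $\Qpriv(f)=O(\Rpriv(f))$.

The relative entropy is $D(\tau\|\rho)=\Tr\tau(\ln\tau-\ln\rho)$. The next three
properties are standard (e.g., see \cite{W18}).

\begin{fact}\label{f:entropy}
\begin{enumerate}
\item If $\bar\rho=\E_a\rho_a$, then $\chi(\rho)=\E_aD(\rho_a\|\bar\rho)$.
\item A state of $k$ qubits has entropy between $0$ and $k\ln2$.
\item If $\Pi$ is a projector, $p=\Tr\Pi\tau$ and $q=\Tr\Pi\rho$, then
$D(\tau\|\rho)\ge p\ln\frac pq+(1-p)\ln\frac{1-p}{1-q}$.
\end{enumerate}
\end{fact}

We also use two elementary facts.

\begin{fact}[Hoeffding's inequality]\label{f:hoeffding}
The average of $t$ independent $[0,1]$-valued variables exceeds its expectation
by $\varepsilon$ or more with probability at most $e^{-2\varepsilon^2t}$. The same
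bound holds for the lower tail.
\end{fact}

\begin{fact}[Nets]\label{f:net}
Every subset of the unit ball of a $d$-dimensional real normed space contains an
$\varepsilon$-net of size at most $(1+2/\varepsilon)^d$.
\end{fact}

A bipartite graph on $A\times B$ will be given by a matrix $P$ with entries
$\pm1$, where $+1$ marks an edge. We put $\lambda(P)=\|P\|/\sqrt{|A||B|}$. For any
matrices $Z_a$ of equal size, applying $P$ to each entry separately gives
\begin{equation}\label{e:spec}
\E_b\Big\|\E_aP(a,b)Z_a\Big\|_F^2\le\lambda(P)^2\,\E_a\|Z_a\|_F^2 ,
\end{equation}
and the same holds with the two sides exchanged. We call $P$ \emph{balanced} if
all its row and column sums vanish. In that case a random edge has density
$1+P(a,b)$ with respect to the uniform distribution, and each of its endpoints is
uniform.

\section{Expanders vs.\ quantum colorings}\label{s:mix}

For a balanced graph $P$, the joint color of a random edge differs from the joint
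color of two independent vertices by $\E_{a,b}P(a,b)\,\rho_a\otimes\sigma_b$. We
bound this difference.

\begin{theorem}\label{t:mix}
Let $P$ be a $\pm1$ matrix on $A\times B$ with $\lambda=\lambda(P)<1/e$. For all
quantum colorings $\rho$ of $A$ and $\sigma$ of $B$,
\[
\Big\|\E_{a,b}P(a,b)\,\rho_a\otimes\sigma_b\Big\|_1
\le\frac{\chi(\rho)\,\chi(\sigma)}{(\ln(1/\lambda)-1)^2}+4\sqrt\lambda .
\]
\end{theorem}

This can be compared with the spectral bound of \cite{GP14}, which is of order
$\sqrt K\lambda$ for $K$ classical colors. The first term is what one expects
from players who reveal their vertices with probabilities $p$ and $p'$, and
otherwise stay silent. They carry information $p\ln|A|$ and $p'\ln|B|$, and the
referee can test the edge with probability $pp'$. The role of the theorem in our
argument is similar to that of the direct product theorem for state
identification in \cite{GKRW06}.

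The proof rests on splitting each color into two parts. One part is a linear
image of a vector of moderate length, so \eqref{e:spec} applies to it. The other
part has small trace.\footnote{The splitting is in the spirit of the substate
theorem \cite{JRS09} and of a lemma of Datta and Renner \cite{DR09}. The
factorization step is Douglas's lemma \cite{D66}. We keep the cross terms
exactly, instead of treating them as an error, and this makes the remainder
linear in the relative entropy.}

\begin{lemma}\label{l:split}
Let $\tau,\rho$ be states with $D(\tau\|\rho)<\infty$, and let $\gamma>e$. There
are matrices $Z$ and $T\succeq0$ such that
\[
\tau=\sqrt\rho\,Z+Z^\dagger\sqrt\rho+T,\qquad
\|Z\|_F\le\sqrt\gamma,\qquad
\Tr T\le\min\Big\{1,\frac{D(\tau\|\rho)}{\ln\gamma-1}\Big\}.
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be the positive part of $\tau-\gamma\rho$, and let $\Pi$ be the
projector onto its range. Put $p=\Tr\Pi\tau$ and $q=\Tr\Pi\rho$, so that
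$\Tr\Delta=p-\gamma q\le p\le1$. If $\Delta\neq0$, then $p>\gamma q$, and $q>0$
because the relative entropy is finite. By Fact~\ref{f:entropy},
\[
D(\tau\|\rho)\ge p\ln\gamma+(1-p)\ln(1-p)\ge p(\ln\gamma-1).
\]
Hence in all cases
\begin{equation}\label{e:delta}
\Tr\Delta\le\min\{1,\ D(\tau\|\rho)/(\ln\gamma-1)\}.
\end{equation}

Let $W=\gamma\rho+\Delta$, so that $\tau\preceq W$, and let $W^+$ be the
pseudo-inverse of $W$. Define
\[
C_1=\sqrt{\gamma\rho}\;W^+\sqrt\tau,\qquad C_2=\sqrt\Delta\;W^+\sqrt\tau .
\]
From $\tau\preceq W$ we get
$C_1^\dagger C_1+C_2^\dagger C_2=\sqrt\tau\,W^+\sqrt\tau\preceq I$, so
$\|C_1\|,\|C_2\|\le1$. Put $U=\sqrt{\gamma\rho}\,C_1$ and $V=\sqrt\Delta\,C_2$.
The range of $\tau$ lies in that of $W$, and therefore
\[
U+V=WW^+\sqrt\tau=\sqrt\tau,\qquad \|V\|_F^2\le\Tr\Delta .
\]

Now let $H=U/2+V=(\sqrt\tau+V)/2$. Then $\|H\|_F\le1$, and
\[
\tau=(U+V)(U+V)^\dagger=UH^\dagger+HU^\dagger+VV^\dagger .
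\]
Take $Z=\sqrt\gamma\,C_1H^\dagger$ and $T=VV^\dagger$. We have
$\sqrt\rho\,Z=UH^\dagger$ and $\|Z\|_F\le\sqrt\gamma$, and the bound on $\Tr T$
follows from \eqref{e:delta}.
\end{proof}

With the lemma in hand, the theorem is a short computation.

\begin{proof}[Proof of Theorem~\ref{t:mix}]
Let $\gamma=1/\lambda$ and $\bar\rho=\E_a\rho_a$. Since
$\rho_a\preceq|A|\bar\rho$, Lemma~\ref{l:split} applies to each pair
$(\rho_a,\bar\rho)$. It gives $\rho_a=L_a+T_a$, where
$L_a=\sqrt{\bar\rho}\,Z_a+Z_a^\dagger\sqrt{\bar\rho}$. In the same way write
$\sigma_b=L_b'+T_b'$. Then
\begin{equation}\label{e:three}
\rho_a\otimes\sigma_b=L_a\otimes\sigma_b+T_a\otimes L_b'+T_a\otimes T_b' .
\end{equation}

Using $\|\sqrt{\bar\rho}\|_F=1$, Jensen's inequality and \eqref{e:spec}, we get
\[
\E_b\Big\|\E_aP(a,b)L_a\Big\|_1
\le2\,\E_b\Big\|\E_aP(a,b)Z_a\Big\|_F
\le2\lambda\sqrt\gamma=2\sqrt\lambda .
\]
Symmetrically, $\E_a\|\E_bP(a,b)L_b'\|_1\le2\sqrt\lambda$. We have
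$\|\sigma_b\|_1=1$ and $\|T_a\|_1\le1$. So after multiplying by $P(a,b)$ and
averaging, each of the first two terms of \eqref{e:three} contributes at most
$2\sqrt\lambda$ in trace norm. The third term contributes at most
\[
\E_a\Tr T_a\cdot\E_b\Tr T_b'\le\frac{\chi(\rho)\,\chi(\sigma)}{(\ln\gamma-1)^2},
\]
by Lemma~\ref{l:split} and the first part of Fact~\ref{f:entropy}.
\end{proof}

\section{An explicit separation}\label{s:explicit}

For $a,b\in\bits^c$ let
\[
P_c(a,b)=(-1)^{a_1+b_1+a_2b_2+\dots+a_cb_c}.
\]
This matrix is balanced. It is the tensor product of a $2\times2$ matrix of norm
$2$ and a Hadamard matrix of order $2^{c-1}$, so $\lambda(P_c)=2^{-(c-1)/2}$.

\begin{definition}[The function $F_{m,c}$]
The inputs are $x=(x_1,\dots,x_m)$ and $y=(y_1,\dots,y_m)$, where each block is
in $\bits^c$. Let $w$ be the number of $i$ with $P_c(x_i,y_i)=1$. Then
$F_{m,c}(x,y)$ is $1$ if $w\ge3m/4$, is $0$ if $w\le2m/3$, and is $*$ otherwise.
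\end{definition}

With public coins the players pick $400$ random positions and send their blocks
at these positions. The referee accepts if more than a $17/24$ fraction of the
pairs are edges. By Fact~\ref{f:hoeffding}, $\Rpub(F_{m,c})=O(c)$.

We prove the quantum lower bound in a robust form, which will be needed in
Section~\ref{s:random}. Say that a protocol \emph{fails} on $(x,y)$ if
$F_{m,c}(x,y)\ne*$ and its error on $(x,y)$ exceeds $2/5$.

\begin{theorem}\label{t:robust}
Let $m\ge100$, $c\ge4\log m+27$ and $1\le k\le10^{-4}c\sqrt m$. Every $k$-qubit
protocol for $F_{m,c}$ fails on more than a $2^{-m}/100$ fraction of all pairs in
$\bits^{mc}\times\bits^{mc}$. In particular, $\Qpriv(F_{m,c})=\Omega(c\sqrt m)$.
\end{theorem}

Take $c=\lceil5\log n\rceil$ and $m=\lfloor n/c\rfloor$, and pad the inputs. This
gives the following.

\begin{corollary}\label{c:explicit}
There is an explicit partial Boolean function $f$ on $n$-bit inputs with
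$\Rpub(f)=O(\log n)$ and $\Qpriv(f)=\Omega(\sqrt{n\log n})$.
\end{corollary}

More generally, the choice $m=\lfloor2^{(c-27)/4}\rfloor$ gives public-coin cost
$O(c)$ and quantum cost $2^{\Omega(c)}$ for every large $c$.

To prove the theorem we build a distribution against the given protocol, one
block at a time. A block is made an edge whenever both messages carry little
information about it. Spreading the information in a message over independent
coordinates is a standard step (cf.\ \cite{CSWY01,GKRW06}).

\begin{lemma}\label{l:fool}
Under the assumptions of Theorem~\ref{t:robust}, let $\rho,\sigma$ be quantum
colorings of $\bits^{mc}$ of dimension $2^k$. Let $\mu$ be the uniform
distribution on pairs $(x,y)$. There is a distribution $\nu$ on pairs such that
\begin{enumerate}
\item $\nu(x,y)\le2^m\mu(x,y)$ for all $x,y$;
\item $\Pr_\nu[F_{m,c}(x,y)=1]\ge0.99$;
\item $\|\E_\nu\rho_x\otimes\sigma_y-\E_\mu\rho_x\otimes\sigma_y\|_1\le0.15$.
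\end{enumerate}
\end{lemma}

\begin{proof}
For a prefix $x_{\le i}$, let $\rho(x_{\le i})$ be the average of $\rho_x$ over
all its completions. Let $\delta_i(x_{<i})\ge0$ be the information of the coloring
$a\mapsto\rho(x_{<i},a)$. That is,
\[
\delta_i(x_{<i})=S(\rho(x_{<i}))-\E_aS(\rho(x_{<i},a)).
\]
For uniform $x$ the sum over $i$ telescopes:
\begin{equation}\label{e:chain}
\sum_{i=1}^m\E_x\delta_i(x_{<i})=\chi(\rho)\le k .
\end{equation}
Define $\sigma(y_{\le i})$ and $\delta_i'(y_{<i})$ in the same way for Bob.

Put $\theta=800k/m$. The distribution $\nu$ is generated in $m$ steps. Suppose
that $x_{<i}$ and $y_{<i}$ have been chosen. Call step $i$ \emph{light} if
$\delta_i(x_{<i})\le\theta$ and $\delta_i'(y_{<i})\le\theta$, and \emph{heavy}
otherwise. In a light step $(x_i,y_i)$ is a uniformly random edge of $P_c$. In a
heavy step it is a uniformly random pair. Each step has density at most $2$ with
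respect to the uniform distribution, which proves the first property.

Given any history, $x_i$ is uniform, because $P_c$ is balanced. So $x$ is uniform
under $\nu$, and the same is true of $y$. The number of heavy steps is at most
$\sum_i(\delta_i+\delta_i')/\theta$. By \eqref{e:chain} and its counterpart for
Bob, its expectation is at most $2k/\theta=m/400$. By Markov's inequality, with
probability at least $0.99$ there are at most $m/4$ heavy steps, and then
$F_{m,c}(x,y)=1$. This is the second property.

For the third, let
\[
\omega_i=\E_\nu\big[\rho(x_{\le i})\otimes\sigma(y_{\le i})\big].
\]
Then $\omega_0=\E_\mu\rho_x\otimes\sigma_y$ and
$\omega_m=\E_\nu\rho_x\otimes\sigma_y$. Condition on $(x_{<i},y_{<i})$. If step
$i$ is heavy, the expectation of $\rho(x_{\le i})\otimes\sigma(y_{\le i})$ equals
$\rho(x_{<i})\otimes\sigma(y_{<i})$. If it is light, the expectation equals this
product plus
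\[
\E_{a,b}P_c(a,b)\,\rho(x_{<i},a)\otimes\sigma(y_{<i},b).
\]
In the light case both colorings have information at most $\theta$. For our range
of $c$ we also have $\ln(1/\lambda(P_c))-1=\frac{c-1}2\ln2-1\ge c/4$. Hence
Theorem~\ref{t:mix} gives
\[
\|\omega_i-\omega_{i-1}\|_1\le\frac{16\,\theta^2}{c^2}+4\cdot2^{-(c-1)/4}.
\]
Summing over $i$, we obtain
\[
\|\omega_m-\omega_0\|_1
\le\frac{16\cdot800^2\,k^2}{mc^2}+4m\,2^{-(c-1)/4}
\le0.1024+4\cdot2^{-6.5}<0.15 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:robust}]
Suppose that a protocol fails with probability at most $2^{-m}/100$ under $\mu$.
Let $\nu$ be given by Lemma~\ref{l:fool} for its two colorings.

Under $\nu$ the protocol fails with probability at most $0.01$, and $F_{m,c}=1$
with probability at least $0.99$. So it accepts with probability at least
$0.98\cdot0.6=0.588$.

Under $\mu$ each block is an edge independently with probability $1/2$. Hence
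$F_{m,c}\ne0$ with probability at most $e^{-m/18}<0.01$, and the protocol accepts
with probability at most $0.4+0.02=0.42$.

The two acceptance probabilities differ by more than $0.15$, which contradicts
the third property of $\nu$.
\end{proof}

The message length was used only in \eqref{e:chain}. Suppose that each player,
separately, shares a finite-dimensional entangled state with the referee. The
referee still ends up with a product $\rho_x\otimes\sigma_y$. Subadditivity and
the Araki--Lieb inequality give $\chi(\rho),\chi(\sigma)\le2k$. So the bound
$\Omega(c\sqrt m)$ holds in that model too.

\section{Random subgraphs as optimal separations}\label{s:random}

The inputs of $F_{m,c}$ have $mc$ bits, but the distributions in
Lemma~\ref{l:fool} are within a factor $2^m$ of uniform. We now show that $O(m)$
bits of input are enough to retain the hardness.

\begin{theorem}\label{t:main}
For every sufficiently large $n$ and every integer $c$ with
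$5\log n\le c\le\sqrt n$, there is a function
$f:\bits^n\times\bits^n\to\{0,1,*\}$ with
\[
\Rpub(f)=O(c)\qquad\text{and}\qquad\Qpriv(f)=\Omega(c\sqrt n).
\]
The implied constants are absolute.
\end{theorem}

\begin{corollary}
There is a partial Boolean function with $\Rpub=O(\log n)$ and
$\Qpriv=\Omega(\sqrt n\log n)$. There is another with $\Rpub=O(\sqrt n)$ and
$\Qpriv=\Omega(n)$.
\end{corollary}

The function $f$ is the restriction of $F_{m,c}$ to random rows and columns. To
analyze it we need to know that a random subgraph is no easier to color than the
whole graph. As in \cite{GP14}, it is essential that the required size depends on
the number of colors only through $\log K$.\footnote{Sampling vertices, unlike
sampling edges, calls for the additional step of passing to canonical colorings.
That step is due to Goldreich, Goldwasser and Ron \cite{GGR98}.
Lemma~\ref{l:sample} is a variant of the subsampling theorems of
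\cite{BHHS11,AIM14}, and we prove it in order to have the failure probability in
the form that we need.}

\begin{lemma}\label{l:sample}
Let $X,Y$ be finite sets, let $\Sigma$ be a set of $K$ colors, and let
$h:X\times Y\times\Sigma\times\Sigma\to\bits$. Suppose that for some $0<\eta\le1$
and all colorings $\alpha:X\to\Sigma$ and $\beta:Y\to\Sigma$,
\[
\E_{x,y}h(x,y,\alpha(x),\beta(y))\ge\eta .
\]
Let $N$ be even, and choose $x^1,\dots,x^N\in X$ and $y^1,\dots,y^N\in Y$
independently and uniformly. The probability that there are
$u,v\in\Sigma^N$ with $h(x^i,y^j,u_i,v_j)=0$ for all $i,j$ is at most
\[
\exp\big(10\ln^2(NK)/\eta-\eta^2N/25\big).
\]
\end{lemma}

\begin{proof}
Put $\varepsilon=\eta/5$, $L=\ln(NK)$ and $t=\lfloor L/\varepsilon\rfloor+1$. Then
$t+1\le2L/\varepsilon$, and the claimed bound is
$\exp(2L^2/\varepsilon-\varepsilon^2N)$. We may assume that it is less than $1$,
which implies $t\le N/2$.

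For $J=(j_1,\dots,j_t)\in[N]^t$ and $s\in\Sigma^t$, define a \emph{canonical
coloring} $\alpha_{J,s}$ of the whole set $X$. It gives $x$ the first color $z$
such that $h(x,y^{j_l},z,s_l)=0$ for all $l\in[t]$, and a fixed default color if
there is no such $z$.

Suppose that $u,v$ as in the statement exist. We claim that for some $J$ and $s$,
\begin{equation}\label{e:canon}
\frac1{N^2}\sum_{i,j}h\big(x^i,y^j,\alpha_{J,s}(x^i),v_j\big)\le\varepsilon .
\end{equation}
Call a pair $(i,z)\in[N]\times\Sigma$ \emph{bad} if $h(x^i,y^j,z,v_j)=1$ for more
than $\varepsilon N$ indices $j$. Choose $J$ uniformly and put $s_l=v_{j_l}$. A bad
pair satisfies all $t$ conditions $h(x^i,y^{j_l},z,s_l)=0$ with probability at
most $e^{-\varepsilon t}<1/(NK)$. So for some $J$ no bad pair satisfies them. The
pair $(i,u_i)$ always does, so the default color is never needed for $x^i$. Thus
no pair $(i,\alpha_{J,s}(x^i))$ is bad, and \eqref{e:canon} follows.

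Now fix $J$ and $s$, and let us bound the probability that \eqref{e:canon} holds
for some $v$. Condition on $y^{j_1},\dots,y^{j_t}$, which determines
$\alpha=\alpha_{J,s}$. Let
\[
\varphi(y,z)=\E_xh(x,y,\alpha(x),z),\qquad\psi(y)=\min_z\varphi(y,z).
\]
The hypothesis of the lemma gives $\E_y\psi(y)\ge\eta$. Fix a set $I$ of $N/2$
indices that do not occur in $J$. By Fact~\ref{f:hoeffding},
\[
\frac2N\sum_{j\in I}\psi(y^j)\ge\eta-\varepsilon
\]
except with probability $e^{-\varepsilon^2N}$. Next condition on all the $y^j$.
For each $j\in I$ and $z\in\Sigma$,
\[
\frac1N\sum_ih(x^i,y^j,\alpha(x^i),z)\ge\varphi(y^j,z)-\varepsilon
\]
except with probability $e^{-2\varepsilon^2N}$. If all these inequalities hold,
then for every $v$ the left side of \eqref{e:canon} is at least
$(\eta-2\varepsilon)/2>\varepsilon$. So the probability in question is at most
$(1+NK/2)e^{-\varepsilon^2N}\le e^{L-\varepsilon^2N}$.

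There are $e^{tL}$ choices of $(J,s)$, and the union bound completes the proof.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let
\[
m=\lfloor n/4\rfloor,\qquad k=\lfloor10^{-4}c\sqrt m\rfloor,\qquad
N=2^n,\qquad\eta=2^{-m}/100 .
\]
For large $n$ the assumptions of Theorem~\ref{t:robust} hold, and $k\le10^{-4}n$.
Choose $x^1,\dots,x^N,y^1,\dots,y^N\in\bits^{mc}$ independently and uniformly.
Identify $[N]$ with $\bits^n$ and define
\[
f(i,j)=F_{m,c}(x^i,y^j).
\]
For every outcome of the choice, $\Rpub(f)\le\Rpub(F_{m,c})=O(c)$.

By Fact~\ref{f:net}, the $k$-qubit states have a $\frac1{50}$-net $\Sigma$ in trace
norm, of size $K\le101^{4^k}$. The operators $0\preceq M\preceq I$ on $2k$ qubits
have a $\frac1{50}$-net $\mathcal M$ in operator norm, of size at most
$101^{16^k}$. For $M\in\mathcal M$ and $\rho,\sigma\in\Sigma$, let
$h_M(x,y,\rho,\sigma)=1$ exactly when
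\[
F_{m,c}(x,y)\neq*\qquad\text{and}\qquad
|\Tr M(\rho\otimes\sigma)-F_{m,c}(x,y)|>2/5 .
\]
Theorem~\ref{t:robust} says that each $h_M$ satisfies the hypothesis of
Lemma~\ref{l:sample}.

Suppose that $\Qpriv(f)\le k$. Replace the measurement and all the messages of a
$k$-qubit protocol for $f$ by their nearest net points. Every acceptance
probability changes by at most $3/50$, so the error stays below $2/5$. Hence for
some $M\in\mathcal M$ there are $u,v\in\Sigma^N$ with $h_M(x^i,y^j,u_i,v_j)=0$ for
all $i,j$. By Lemma~\ref{l:sample} and the union bound over $\mathcal M$, this
happens with probability at most
\[
\exp\Big(5\cdot16^k+\frac{10\,(n+5\cdot4^k)^2}{\eta}-\frac{\eta^2\,2^n}{25}\Big).
\]
Since $k\le10^{-4}n$ and $m\le n/4$, the two positive terms are $O(2^{0.26n})$,
while the subtracted term is $\Omega(2^{n/2})$. So the probability is less than
$1$ for large $n$, and some choice gives $\Qpriv(f)>k$.
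\end{proof}

\subsection{Upper bound on the gap}

Theorem~\ref{t:main} cannot be improved by more than a constant factor. This
follows from Newman's reduction of randomness \cite{N91} and the row-and-column
argument known from the equality function \cite{A96,BK97}. We recall the proof.

\begin{fact}
Every $f:\bits^n\times\bits^n\to\{0,1,*\}$ satisfies
$\Rpriv(f)=O(\sqrt n\cdot\Rpub(f))$. Hence the same bound holds for $\Qpriv(f)$.
\end{fact}

\begin{proof}
Take a public-coin protocol of cost $c$. By Fact~\ref{f:hoeffding} and the union
bound over inputs, there are $r^2$ values of the coins, with $r=O(\sqrt n)$, such
that on every input in the domain at most a $2/5$ fraction of them lead to an
error. Arrange these values in an $r\times r$ table. Alice privately picks a row,
and sends its number together with her $r$ messages for that row. Bob does the
same with a column. The row and the column meet in a uniformly random entry, for
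which the referee has both messages. The cost is $O(rc)$, and a constant number
of repetitions reduces the error to $1/3$.
\end{proof}

\section{Discussion}

Our functions are partial, and we do not settle the case of \emph{total}
functions. The proof of Lemma~\ref{l:fool} passes from $0$-inputs to $1$-inputs
through many small steps, and the intermediate distributions lie outside the
promise. A total function leaves no room for such steps. A natural candidate is
the identity $ax+b=y$ between polynomials of degree about $n$ over a field of size
$n^{O(1)}$, where Alice holds $(x,y)$ and Bob holds $(a,b)$. With public coins it
can be tested at a random point. However, the values at different points have
only limited independence, and our argument does not apply. The recent ways of
making quantum advantage total \cite{G26,LG26} use interaction, so they do not
seem to help here.

A second question concerns explicitness. For input length $n$ and block length
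$c$, the function $F_{m,c}$ gives the lower bound $\Omega(\sqrt{cn})$, while the
random restriction gives $\Omega(c\sqrt n)$. An explicit set of rows and columns
that behaves as in Lemma~\ref{l:sample} would close this gap. As with partition
expanders, the difficulty is to achieve logarithmic dependence on the number of
colors without making random choices.

\end{document}
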